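# Taut orientations and stable commutator length in free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Heuer's conjecture that the stable commutator length of a word $w$ in a free group is at least $(\pi(w)-1)/2$, where $\pi(w)$ is its primitivity rank. The lower bound comes from a combinatorial area argument, resembling Lackenby's treatment of singular surfaces in taut ideal triangulations. On the way, we show that every compressed subgroup of a free group is isometrically embedded for stable commutator length. This proves the isometry conjecture of Calegari and Walker.

**AMS Classification numbers.** Primary: 20E05. Secondary: 20F65, 57M07

**Keywords:** Stable commutator length, primitivity rank, compressed subgroup, taut orientation

## 1 Introduction

Culler [4] noticed that the cube of a commutator is always a product of just two commutators. So a surface bounding a power of a word can be much more efficient than the obvious one, and it is natural to ask how much can be saved. For the longitude of a knot, the answer is given by Gabai's theorem [7] that singular surfaces do no better than embedded ones. Lackenby [12] found a combinatorial proof of this. He oriented the faces of a triangulation so that every angle becomes zero or straight, and then bounded the area of an arbitrary singular surface from below, one disc at a time. In this paper, we work in free groups, where there is no ambient 3–manifold, and settle two conjectures. One step in the proof of the first is an area estimate analogous to his.

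**Definition.** Let $F$ be a finitely generated free group and let $w$ be a non-trivial element of $[F,F]$. Its *commutator length* $\mathrm{cl}(w)$ is the least number of commutators with product $w$. Its *stable commutator length* is $\mathrm{scl}(w)=\lim \mathrm{cl}(w^n)/n$. Its *primitivity rank* $\pi(w)$, introduced by Puder [17], is the least rank of a subgroup $H\le F$ that contains $w$, but does not contain it as a member of a free basis.

For example, a product of $g$ commutators in $2g$ distinct basis elements has $\mathrm{cl}=g$, $\mathrm{scl}=g-\frac12$ and $\pi=2g$. In general $\pi(w)\le 2\,\mathrm{cl}(w)$, because the entries of the commutators generate a subgroup $H$ with $w\in[H,H]$. Our main result is the stable form of this inequality. The example shows that it is sharp.

**Theorem 1.** *Let $w$ be a non-trivial element of $[F,F]$. Then there is a subgroup $H\le F$ such that $w\in[H,H]$ and $\mathrm{rank}(H)\le 2\,\mathrm{scl}(w)+1$. In particular,*
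$$\mathrm{scl}(w)\ \ge\ \frac{\pi(w)-1}{2}.$$

The displayed inequality was conjectured by Heuer [9]; see also [8]. It implies that $2\,\mathrm{cl}(w^n)-1\ge n(\pi(w)-1)$ for all $n\ge1$. The case $\pi(w)=2$ is a theorem of Duncan and Howie [6]. We are not aware of any earlier lower bound on $\mathrm{scl}(w)$ that grows with $\pi(w)$.

The proof requires us to compare stable commutator length in a subgroup with that in $F$. Recall from [1] that scl extends to null-homologous real chains of group elements. A homomorphism is an *isometry* if it preserves the scl of every such chain. Following Dicks and Ventura [5], a finitely generated subgroup $H\le F$ is *compressed* if every subgroup of $F$ containing $H$ has rank at least that of $H$.

**Theorem 2.** *The inclusion of a compressed subgroup into $F$ is an isometry.*

For instance, if $x_1,y_1,\dots,x_g,y_g$ are linearly independent in $H_1(F;\mathbb Q)$, they freely generate a compressed subgroup. So $[x_1,y_1]\cdots[x_g,y_g]$ has scl equal to $g-\frac12$. Also, a subgroup of least rank with $w\in[H,H]$ is compressed. So $H$ may be chosen in Theorem 1 so that $w$ has the same scl in $H$ as in $F$.

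Theorem 2 is evident for a free factor. We will show that a compressed subgroup comes arbitrarily close to being a free factor when one passes to finite covers. This is best said using graphs. Our graphs have oriented edges, and maps between them send vertices to vertices and edges to edges, preserving orientation.

**Definition.** Let $\Delta\to\Gamma$ be a surjective map of finite graphs. If it factors through a surjection $\Delta\to\Delta'$, we call $\Delta'$ an *intermediate graph*. The map is *compressed* if $\chi(\Delta')\le\chi(\Delta)$ for every intermediate graph. A *pinch* identifies two vertices with the same image in $\Gamma$. A *fold* identifies two edges that have the same image in $\Gamma$, and have the same initial vertex or the same terminal vertex. The fold is *wasteful* if the two edges agree at both ends.

A pinch lowers $\chi$ by one, a wasteful fold raises $\chi$ by one, and any other fold is a homotopy equivalence [20].

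**Theorem 3.** *Let $\Delta\to\Gamma$ be compressed, with $\Gamma$ connected, and let $\varepsilon>0$. Then there is a finite cover $\tilde\Gamma\to\Gamma$, possibly disconnected, with the following property. If $n$ is its degree, the pulled-back map $\tilde\Delta\to\tilde\Gamma$ is a composition of pinches and folds, of which at most $\varepsilon n$ are wasteful folds.*

A subgroup of rank two is always compressed, since no subgroup containing it is cyclic. Hence Theorem 2 has the following consequence, which is the Isometry Conjecture of Calegari and Walker [2].

**Corollary 4.** *Every injective homomorphism from a free group of rank two to a free group is an isometry.*

Several sources of isometries were already known. They include random homomorphisms between free groups [2], maps that raise basis elements to powers [3], and inclusions of homologically injective subsurfaces into surfaces with boundary [15]. The closest relative of Theorem 3 is Jaikin-Zapirain's theorem that compressed subgroups are $L^2$–independent [10]. That is a statement about homology, whereas we need to move surfaces, and we do not use it.

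Our arguments borrow from several places besides [12]. Counting the local extrema around a polygon goes back to [6], and was developed by Louder and Wilton [14]. Unfolding a graph at a cut vertex of a Whitehead graph is used as in [21]. Lemma 6 is an instance of the principal sequence of partitions of a submodular function [16], and Shomroni [19] has used polymatroids on graphs for related problems. The random heights in Section 2 were suggested by spatial coupling in coding theory [11].

## 2 Constructing folding sequences

This section contains the proof of Theorem 3. The simplest case is where $\Delta$ is a circle double covering a loop $\Gamma$. In the $n$–fold cyclic cover, one pinch is enough to start a run of folds that travels all the way round, and only the last of these is wasteful. In general, folding tends to stall and must be restarted by further pinches. We will make the pinches in order of a random height function, and show that on average almost no more are needed than the Euler characteristic requires.

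Fix a compressed map $\Delta\to\Gamma$ with $\Gamma$ connected. For a vertex or edge $\tau$ of $\Gamma$, let $\Delta_\tau$ be the set of cells above it. A *half-edge* is an end of an edge, and the opposite end to $x$ is written $\bar x$. If $x$ is an end of $e$ at the vertex $v$, then taking endpoints gives a map $\partial_x\colon\Delta_e\to\Delta_v$.

For a partition $P$ of $\Delta_\tau$, let $|P|$ be the number of classes and put $\rho(P)=|\Delta_\tau|-|P|$. An intermediate graph is the same thing as a partition $Q_\tau$ of each $\Delta_\tau$, such that each $\partial_x$ sends classes into classes. So being compressed means that
$$\sum_v\rho(Q_v)\ \ge\ \sum_e\rho(Q_e) \tag{1}$$
for all such families.

Let $\mathcal T$ be the universal cover of $\Gamma$, and let $\hat\Delta\to\mathcal T$ be the pull-back of $\Delta$. The fibre over a cell $\tau$ of $\mathcal T$ is a copy of the fibre over its image, and we again write it as $\Delta_\tau$. Give the edges of $\mathcal T$ independent random numbers $\xi_e$, uniform in $[0,1]$. These determine a *height function* $h$ on the vertices of $\mathcal T$, which increases by $\xi_e$ along $e$. It is unique up to adding a constant.

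For $t\in\mathbb R$, form $\hat\Delta(t)$ from $\hat\Delta$ by collapsing $\Delta_v$ to a point whenever $h(v)<t$. Let $P_\tau(t)$ be the partition of $\Delta_\tau$ according to the components of $\hat\Delta(t)$. For a vertex $v$, put
$$P_v^*=P_v(h(v)).$$
This records which points above $v$ are joined once all lower fibres have been collapsed. Its distribution depends only on the image of $v$ in $\Gamma$. In sums of expectations over the cells of $\Gamma$, we use any one lift of each cell.

**Proposition 5.** $\displaystyle\sum_v \mathbb E\big(|P_v^*|-1\big)\le\chi(\Delta)-\chi(\Gamma).$

**Proof of Theorem 3 from Proposition 5.** Write $\delta=\chi(\Delta)-\chi(\Gamma)$, which is non-negative. We first replace the random model by a finite one.

Define $P_v^R$ in the same way as $P_v^*$, but using only paths that lie over the ball of radius $R$ about $v$. Finitely many paths account for all the identifications in $P^*_v$, so $P_v^R=P_v^*$ for large $R$. By bounded convergence, we may fix $R$ so that
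$$\sum_v\mathbb E(|P_v^R|-1)\le\delta+\varepsilon/3.$$

The partition $P^R_v$ depends only on which vertices of the ball are strictly lower than $v$. Almost surely, no other vertex of the ball has the same height as $v$. So replacing each $\xi_e$ by $\lceil W\xi_e\rceil$ leaves $P^R_v$ unchanged once the integer $W$ is large enough. We may therefore fix $W$ so that the above sum is at most $\delta+2\varepsilon/3$ when the increments are uniform in $\{1,\dots,W\}$.

Choose a finite cover $\Gamma'$ of $\Gamma$, of degree $n'$ say, having no embedded cycle of length at most $2R+1$. This exists because free groups are residually finite. Give its edges independent increments $\xi_e$, uniform in $\{1,\dots,W\}$. For an integer $L>2RW$, let $\tilde\Gamma$ be the cover of $\Gamma'$ with vertices $(v,z)$, where $0\le z<L$, and in which an edge $e$ from $v$ to $v'$ lifts to edges from $(v,z)$ to $(v',\,z+\xi_e \bmod L)$. Its degree over $\Gamma$ is $n=n'L$. Call $z$ the height of $(v,z)$.

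Starting with $\tilde\Delta$, fold until no folds remain. Then go through the vertices of $\tilde\Gamma$ in order of increasing height, breaking ties arbitrarily. At each vertex, pinch the points above it together one at a time, and again fold until no folds remain. The process ends with $\tilde\Gamma$.

Consider a vertex $(v,z)$ with $RW\le z<L-RW$. The ball of radius $R$ about it is a tree, on which the heights are distributed as in the finite model. When its turn comes, the current graph is immersed in $\tilde\Gamma$, and the fibres over all lower vertices are single points. An immersion of a connected graph into a tree is injective. So points in the same class of $P^R_{(v,z)}$ have already been identified, and at most $|P^R_{(v,z)}|-1$ pinches are made at this vertex.

At any other vertex, the number of pinches is at most the size of the original fibre. If $\Delta$ has $N$ vertices, the expected total number of pinches is therefore at most
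$$n(\delta+2\varepsilon/3)+2RWn'N.$$
For large $L$, this is at most $n(\delta+\varepsilon)$. So some choice of increments gives at most $n(\delta+\varepsilon)$ pinches. The number of pinches minus the number of wasteful folds is $\chi(\tilde\Delta)-\chi(\tilde\Gamma)=n\delta$, and the theorem follows. $\square$

It remains to prove Proposition 5. The hypothesis on $\Delta$ enters through the following lemma, which extends (1) to random partitions that are only compatible in distribution.

**Lemma 6.** *For each cell $\tau$ of $\Gamma$, let $P_\tau$ be a random partition of $\Delta_\tau$. Suppose that whenever $x$ is an end of $e$ at $v$, the pull-back $\partial_x^{-1}P_v$ has the same distribution as $P_e$. Then*
$$\sum_v\mathbb E\,\rho(P_v)\ \ge\ \sum_e\mathbb E\,\rho(P_e).$$

**Proof.** For $S\subset\Delta_\tau$, let $r_\tau(S)$ be the expected number of classes of $P_\tau$ that meet $S$. The hypothesis gives $r_e(S)=r_v(\partial_xS)$. For $0\le\theta\le1$, put
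$$f_\tau(\theta)=\min_Q\sum_{S\in Q}\big(r_\tau(S)-\theta\big),$$
where $Q$ ranges over the partitions of $\Delta_\tau$. Let $Q_\tau(\theta)$ be a minimiser with as few classes as possible.

The function $f_\tau$ is continuous and piecewise linear, with slope $-|Q_\tau(\theta)|$ at all but finitely many points. Since $r_\tau$ is subadditive, $f_\tau(0)=r_\tau(\Delta_\tau)=\mathbb E|P_\tau|$. Since $r_\tau(S)\ge1$ for non-empty $S$, with equality for singletons, $f_\tau(1)=0$. Hence
$$\int_0^1\rho(Q_\tau(\theta))\,d\theta=\mathbb E\,\rho(P_\tau). \tag{2}$$

We claim that, for each $\theta$, the partitions $Q_\tau(\theta)$ define an intermediate graph. If not, there is a class $S$ of some $Q_e(\theta)$ whose image under some $\partial_x$ meets classes $T_1,\dots,T_k$ of $Q_v(\theta)$, where $k\ge2$. Put $S_i=S\cap\partial_x^{-1}T_i$, so that the $S_i$ partition $S$. Splitting $S$ into these sets does not improve on $Q_e(\theta)$, and so
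$$\sum_i r_e(S_i)-r_e(S)\ \ge\ (k-1)\theta.$$

For disjoint subsets $U_1,\dots,U_k$ of $\Delta_v$, consider the quantity $\sum_i r_v(U_i)-r_v(\bigcup_i U_i)$. It is the expected sum, over the classes of $P_v$, of $\max\{0,j-1\}$, where $j$ is the number of the $U_i$ that the class meets. So it does not decrease when we enlarge each $U_i$ from $\partial_xS_i$ to $T_i$. Therefore
$$\sum_i r_v(T_i)-r_v\Big(\bigcup_i T_i\Big)\ \ge\ (k-1)\theta.$$
Merging $T_1,\dots,T_k$ now gives a minimiser with fewer classes than $Q_v(\theta)$. This contradiction proves the claim.

Apply (1) to the partitions $Q_\tau(\theta)$, integrate over $\theta$, and use (2). $\square$

**Proof of Proposition 5.** As $t$ increases, $P_\tau(t)$ becomes coarser. So it changes only finitely often, and it takes a constant value $P_\tau(-\infty)$ for all sufficiently negative $t$. For large $t$ it has a single class. An edge lies in the same component as its endpoints, so
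$$P_e(t)=\partial_x^{-1}P_v(t) \tag{3}$$
whenever $x$ is an end of $e$ at $v$. The partitions $P_\tau(-\infty)$ do not depend on the additive constant in $h$, and their distributions are invariant under covering transformations. Lemma 6 therefore gives
$$\sum_v\mathbb E\,\rho(P_v(-\infty))\ \ge\ \sum_e\mathbb E\,\rho(P_e(-\infty)). \tag{4}$$

We now compare the changes at vertices with the changes at edges. Let $x$ be an end of an edge $e$ of $\mathcal T$, at the vertex $v$. Cut $\mathcal T$ at the midpoint of $e$, and consider the half that does not contain $v$. Let $M_x(t)$ be the partition of $\Delta_e$ given by the components of the part of $\hat\Delta(t)$ over that half. Let $J_x$ be the finite set of times at which $M_x$ changes. Because $\mathcal T$ is a tree:

- $P_e(t)$ is generated by $M_x(t)$ and $M_{\bar x}(t)$;
- for $t\le h(v)$, the partition $P_v(t)$ is generated by the images of the partitions $M_y(t)$, where $y$ ranges over the half-edges at $v$.

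Condition on all the increments other than $\xi_e$. Then $J_x-h(v)$ is a fixed finite set translated by $\pm\xi_e$. The sets $J_{\bar x}-h(v)$ and $J_y-h(v)$, for the other half-edges $y$ at $v$, are fixed. So, almost surely, $J_x$ is disjoint from $J_{\bar x}$, from each such $J_y$, and from $\{h(v)\}$.

Let $g_x$ be the total increase in $\rho(P_e(t))$ at the times in $J_x$. Each change in $P_e$ occurs at a time in exactly one of $J_x$ and $J_{\bar x}$. Hence
$$|\Delta_e|-1-\rho(P_e(-\infty))=g_x+g_{\bar x}. \tag{5}$$

A time in $J_x$ later than $h(v)$ contributes nothing to $g_x$, since by then $P_e$ has a single class. At a time in $J_x$ earlier than $h(v)$, the only classes of $P_v$ that can merge are those meeting $\partial_x\Delta_e$. By (3), these correspond bijectively to the classes of $P_e$, both before and after the change. So $\rho(P_v)$ and $\rho(P_e)$ increase by the same amount. Each change in $P_v$ up to time $h(v)$ arises in this way from exactly one half-edge at $v$. Hence
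$$\rho(P_v^*)-\rho(P_v(-\infty))=\sum_{x\text{ at }v}g_x. \tag{6}$$

The expectation of $g_x$ depends only on the image of $x$ in $\Gamma$. Take expectations in (5) and (6), and sum over the edges and the vertices of $\Gamma$ respectively. The right-hand sides agree, since each half-edge of $\Gamma$ occurs once in each. With (4), this gives
$$\sum_v\mathbb E\,\rho(P_v^*)\ \ge\ \sum_e(|\Delta_e|-1).$$
Therefore
$$\sum_v\mathbb E(|P_v^*|-1)\ \le\ \sum_v(|\Delta_v|-1)-\sum_e(|\Delta_e|-1)=\chi(\Delta)-\chi(\Gamma).\qquad\square$$

## 3 Singular surfaces and taut orientations

We now prove Theorems 1 and 2. It is helpful to recall the shape of the argument in [12]. A singular surface is first put into normal form, so that it is a union of discs. Each disc has a combinatorial area, and these add up to a multiple of the Euler characteristic. A transverse orientation then gives a lower bound for the area of each disc, and the sum of these bounds can be computed. The proof of Proposition 9 has a similar shape, but our final sum is large enough only for sufficiently well connected surfaces. The other surfaces will be handled by induction.

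Let $\Gamma$ be a finite graph. Let $c\colon C\to\Gamma$ be an immersion, where $C$ is a finite union of oriented circles, subdivided into edges that map to edges. We call the edges of $C$ *letters* and its vertices *corners*. A letter is *positive* or *negative* according to the direction in which it runs over its image. A set of letters is *balanced* if it contains equally many of each sign. We say that $c$ is *balanced* if the set of letters over each edge is balanced. This holds exactly when $c$ is null-homologous.

**Definition.** A *pairing of degree $d$* consists of a $d$–fold covering $C'\to C$, possibly disconnected, and a perfect matching of the letters of $C'$. Matched letters must lie over the same edge of $\Gamma$ and have opposite signs.

A pairing determines an oriented surface $S$ with boundary $C'$. There is a rectangle for each matched pair, and the free ends of the rectangles are the sides of a collection of polygons. Explicitly, the polygons are the cycles of the following permutation of the corners of $C'$: take the letter leaving a corner, pass to its partner, and go to the corner at which the partner ends. Then $\chi(S)$ is the number of polygons minus the number of rectangles.

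For a polygon $D$ with $k$ sides, define $\mathrm{Area}(D)=k-2$. Each rectangle supplies two sides, so
$$\sum_D\mathrm{Area}(D)=-2\chi(S). \tag{7}$$

Write $\mathrm{scl}_\Gamma(c)$ for the stable commutator length of the chain that a balanced $c$ defines in $\pi_1(\Gamma)$, summed over the components if $\Gamma$ is disconnected. The normal form theorem that we need is due in essence to Culler [4]; see [1, Sections 2.6 and 4.1]. It states that
$$2\,\mathrm{scl}_\Gamma(c)=\inf\frac{-\chi(S)}{d}, \tag{8}$$
where the infimum is over all pairings.

Suppose that the letters of $C$ over an edge $e$ are divided into two sets $A$ and $B$. For a given pairing, let $\lambda(A,B)$ be the number of rectangles that join a lift of a letter in $A$ to a lift of a letter in $B$.

**Lemma 7.** *Let $c$ be balanced, and consider a pairing of degree $d$ with surface $S$.*

(i) *If $\lambda(A,B)<d$, then $A$ and $B$ are balanced.*

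(ii) *If $A$ and $B$ are balanced, then there is a pairing of degree $d$ in which no rectangle joins $A$ to $B$, and whose surface $S'$ satisfies $-\chi(S')\le-\chi(S)+\lambda(A,B)$.*

**Proof.** Among the rectangles joining $A$ to $B$, let $\lambda_+$ have a positive letter on the $A$ side, and let $\lambda_-$ have a negative one. Then $\lambda_+-\lambda_-$ is $d$ times the sum of the signs of the letters in $A$. If $\lambda_++\lambda_-<d$, this sum must vanish, which proves (i).

In (ii), we have $\lambda_+=\lambda_-$. Take one rectangle of each kind, and rematch their four letters within $A$ and within $B$. This multiplies the permutation of the corners by two transpositions, so it lowers the number of polygons by at most two. The number of rectangles is unchanged. After $\lambda(A,B)/2$ such steps, we have the required pairing. $\square$

We can now transfer surfaces across a compressed map.

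**Proposition 8.** *Let $\Delta\to\Gamma$ be compressed, with $\Gamma$ connected. Let $c\colon C\to\Delta$ be balanced, and suppose that its composition with $\Delta\to\Gamma$ is an immersion. Then $\mathrm{scl}_\Delta(c)=\mathrm{scl}_\Gamma(c)$.*

**Proof.** A pairing in $\Delta$ is also a pairing in $\Gamma$, so $\mathrm{scl}_\Gamma(c)\le\mathrm{scl}_\Delta(c)$.

For the reverse inequality, let $\ell$ be the number of letters of $C$, and let $\varepsilon>0$. Take the cover of degree $n$ and the sequence of pinches and folds given by Theorem 3. Let $\tilde c$ be the full pull-back of $c$ to $\tilde\Delta$. In every graph of the sequence, $\tilde c$ is a balanced immersion, with at most $\ell$ letters over each edge.

Work backwards along the sequence. Undoing a pinch does not alter the set of pairings, so it preserves scl. Undoing a fold that is not wasteful also preserves scl, since such a fold is a homotopy equivalence. Undoing a wasteful fold divides the letters over one edge into two balanced sets. For a pairing of degree $d$, these have $\lambda\le d\ell$. So by Lemma 7(ii) and (8), the quantity $2\,\mathrm{scl}$ increases by at most $\ell$. Thus
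$$2\,\mathrm{scl}_{\tilde\Delta}(\tilde c)\le2\,\mathrm{scl}_{\tilde\Gamma}(\tilde c)+\varepsilon n\ell.$$

A pairing of degree $d$ for $\tilde c$ in $\tilde\Delta$ is a pairing of degree $nd$ for $c$ in $\Delta$, with the same surface. Hence $n\,\mathrm{scl}_\Delta(c)\le\mathrm{scl}_{\tilde\Delta}(\tilde c)$. A pairing of degree $d$ for $c$ in $\Gamma$ pulls back to one of degree $d$ for $\tilde c$ in $\tilde\Gamma$, whose surface is an $n$–fold cover of the original. Hence $\mathrm{scl}_{\tilde\Gamma}(\tilde c)\le n\,\mathrm{scl}_\Gamma(c)$. Combining these inequalities,
$$2\,\mathrm{scl}_\Delta(c)\le2\,\mathrm{scl}_\Gamma(c)+\varepsilon\ell.$$
Now let $\varepsilon$ tend to zero. $\square$

**Proof of Theorem 2.** Realise $F$ as the fundamental group of a rose. Represent the compressed subgroup $H$ by an immersion of a finite connected graph $\Delta$ into the rose [20], and let $\Gamma$ be its image. For any intermediate graph $\Delta'$, the image of $\pi_1(\Delta')$ in $F$ contains $H$. So
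$$1-\chi(\Delta')\ge\mathrm{rank}(H)=1-\chi(\Delta),$$
and $\Delta\to\Gamma$ is compressed.

By homogeneity and continuity of scl [1, Section 2.6], it suffices to consider integral chains. Since $-g$ may be replaced by $g^{-1}$, a null-homologous integral chain in $H$ is represented by a balanced immersion $c\colon C\to\Delta$. Proposition 8 gives $\mathrm{scl}_\Delta(c)=\mathrm{scl}_\Gamma(c)$. The latter is the scl of the chain in $F$, because $\Gamma$ is a retract of the rose. $\square$

We next introduce the analogue of a taut ideal triangulation. Let $c\colon C\to\Gamma$ be a surjective immersion. The *Whitehead graph* at a vertex $v$ of $\Gamma$ has a vertex for each half-edge at $v$. It has an edge for each corner of $C$ over $v$, joining the two half-edges that $c$ uses there. It has no loops, as $c$ is an immersion. If $x$ is an end of $e$, then the corners incident to $x$ correspond bijectively to the letters over $e$.

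**Definition.** A *taut orientation* for $c$ is an orientation of the edges of all the Whitehead graphs, such that

- no Whitehead graph contains a directed cycle, and
- each Whitehead graph has exactly one source and exactly one sink.

Lempel, Even and Cederbaum [13] showed that a finite connected graph with at least two vertices, no loops and no cut vertex always has such an orientation.

Each polygon of a pairing traces out a closed walk in a Whitehead graph. A side of the polygon is a passage through some vertex $x$ of that graph, from one corner to the next. Given a taut orientation, we say that the side is *cusped* if these two corners both point towards $x$ or both point away from $x$. Otherwise, it is *flat*. These play the roles of the zero and straight angles of [12].

**Proposition 9.** *Suppose that $c$ has a taut orientation. Consider a pairing of degree $d$ such that $\lambda(A,B)\ge d$ whenever the letters over an edge are divided into two non-empty sets $A$ and $B$. Then its surface satisfies $-\chi(S)\ge-d\chi(\Gamma)$.*

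**Proof.** Number the vertices of each Whitehead graph so that all its edges point upwards. A polygon $D$ has a cusped side at the highest vertex of its walk, and another at the lowest. Hence $\mathrm{Area}(D)$ is at least the number of flat sides of $D$.

Let $x$ be an end of an edge $e$, and suppose that $x$ is neither a source nor a sink. The corners pointing towards $x$ and those pointing away from $x$ divide the letters over $e$ into non-empty sets $A$ and $B$. Each rectangle joining $A$ to $B$ supplies a flat side at $x$. So there are at least $d$ flat sides at $x$. By (7),
$$-2\chi(S)=\sum_D\mathrm{Area}(D)\ \ge\ d\sum_v(\mathrm{valence}(v)-2)=-2d\chi(\Gamma).\qquad\square$$

Now let $w$ be as in Theorem 1. After conjugating, we may represent it by an immersion of a single circle $C$ into the rose. A *carrier* is a graph $\Gamma$ with a surjective balanced map $C\to\Gamma$, through which this immersion factors. Carriers are quotients of $C$, so they are connected and there are only finitely many.

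A carrier $\Gamma'$ *refines* $\Gamma$ if $C\to\Gamma$ factors through $\Gamma'$. Let $\mu(\Gamma)$ be the least value of $-\chi(\Gamma')$ over all carriers $\Gamma'$ that refine $\Gamma$, including $\Gamma$ itself.

**Proposition 10.** *Every carrier $\Gamma$ satisfies $2\,\mathrm{scl}_\Gamma(w)\ge\mu(\Gamma)$.*

**Proof of Theorem 1 from Proposition 10.** The image $\Gamma$ of $C$ in the rose is a carrier, and $\mathrm{scl}_\Gamma(w)=\mathrm{scl}(w)$. So some carrier $\Gamma'$ has $-\chi(\Gamma')\le2\,\mathrm{scl}(w)$. Base $\Gamma'$ at the initial point of $w$, and let $H$ be the image of $\pi_1(\Gamma')$ in $F$. Its rank is at most $1-\chi(\Gamma')$. Since $C$ is null-homologous in $\Gamma'$, we have $w\in[H,H]$. In particular, $w$ is not a member of a free basis of $H$. $\square$

**Proof of Proposition 10.** We use induction over the finite set of carriers, assuming the result for all proper refinements of $\Gamma$. There are two cases.

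**Case 1.** *Some proper refinement $\Gamma'$ has $-\chi(\Gamma')=\mu(\Gamma)$.*

Every intermediate graph for $\Gamma'\to\Gamma$ is a carrier that refines $\Gamma$. So this map is compressed. Also, $\mu(\Gamma')=\mu(\Gamma)$. By Proposition 8 and induction,
$$2\,\mathrm{scl}_\Gamma(w)=2\,\mathrm{scl}_{\Gamma'}(w)\ge\mu(\Gamma')=\mu(\Gamma).$$

**Case 2.** *No proper refinement attains $\mu(\Gamma)$.*

Then $\mu(\Gamma)=-\chi(\Gamma)$. As Euler characteristics are integers, every proper refinement $\Gamma'$ satisfies
$$-\chi(\Gamma')\ \ge\ \mu(\Gamma')\ \ge\ -\chi(\Gamma)+1. \tag{9}$$

We first show that $\Gamma$ has a taut orientation. Each Whitehead graph is connected. Otherwise we could split the corresponding vertex in two, obtaining a proper refinement with smaller $-\chi$, contrary to (9).

Suppose that the Whitehead graph at $v$ has a cut vertex $x$, which is an end of the edge $e$. Write this graph as $W_1\cup W_2$, where $W_1\cap W_2=\{x\}$ and each $W_i$ contains an edge. Split $v$ into vertices $v_1$ and $v_2$, sending the corners in $W_i$ to $v_i$. Split $e$ into edges $e_1$ and $e_2$, sending a letter to $e_i$ when its corner at $x$ lies in $W_i$. Every other half-edge at $v$ belongs to just one $W_i$, and is attached to $v_i$. This defines a quotient $\Gamma'$ of $C$ with $\chi(\Gamma')=\chi(\Gamma)$.

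To see that $\Gamma'$ is a carrier, direct each corner along $C$. Since $C\to\Gamma$ is balanced, every vertex of the Whitehead graph then has equal in-degree and out-degree. In $W_i$, this holds at every vertex other than $x$, and therefore also at $x$. So the letters over $e_i$ are balanced. Thus $\Gamma'$ is a proper refinement, which again contradicts (9). Hence there are no cut vertices, and $\Gamma$ has a taut orientation by [13].

Now consider any pairing in $\Gamma$, with degree $d$ and surface $S$. If it satisfies the hypothesis of Proposition 9, then $-\chi(S)\ge-d\chi(\Gamma)$.

If it does not, then the letters over some edge $e$ divide into non-empty sets $A$ and $B$ with $\lambda(A,B)<d$. By Lemma 7(i), these sets are balanced. So we obtain a proper refinement $\Gamma'$ on replacing $e$ by two parallel edges, one carrying $A$ and the other carrying $B$. Lemma 7(ii) provides a pairing of degree $d$ in $\Gamma'$, with surface $S'$. Using (8), induction and (9),
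$$-\chi(S)+\lambda(A,B)\ \ge\ -\chi(S')\ \ge\ 2d\,\mathrm{scl}_{\Gamma'}(w)\ \ge\ d\,\mu(\Gamma')\ \ge\ -d\chi(\Gamma)+d.$$
Since $\lambda(A,B)<d$, we again have $-\chi(S)\ge-d\chi(\Gamma)$.

This holds for every pairing, so (8) gives $2\,\mathrm{scl}_\Gamma(w)\ge-\chi(\Gamma)=\mu(\Gamma)$. $\square$

## 4 Further questions

Our arguments rely on two features of the setting: the surfaces are orientable, and the target is a graph. The first two questions below ask how far these are needed. The third concerns the covers of Section 2.

(1) Wilton's stable primitivity rank (see [18]) is defined using a wider class of 2–complexes than orientable surfaces. The conjecture that it always equals $\pi(w)-1$ is stronger than Heuer's, and we have not settled it. Lemma 7 uses the signs of the letters in an essential way. For which other classes of complexes, such as non-orientable surfaces, does the bound of Theorem 1 hold?

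(2) Is Theorem 2 true for compressed subgroups of closed surface groups? Marchand's results on subsurfaces [15] are a natural starting point. A different construction would be required, since Proposition 5 depends on the universal cover being a tree.

(3) The proof of Theorem 3 gives no bound on the degree $n$, because it gives no bound on the radius $R$. How large must $n$ be, in terms of $\varepsilon$ and the size of $\Delta$? An answer would control the degree of the surfaces produced by Proposition 8.
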